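\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Bad}{\operatorname{Bad}}

\title{From Grassmannian Complexes to Optimal Hardness\\ of Short Independent Vectors and Unique Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

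\begin{document}
\maketitle

\begin{abstract}
We prove that for every $\epsilon>0$, the shortest independent vectors problem (SIVP) on Euclidean lattices of rank $n$ is NP-hard to approximate within $n^{1/2-\epsilon}$, by a deterministic reduction. The exponent is optimal unless $\mathrm{NP}=\mathrm{coNP}$. To the best of our knowledge, hardness was not previously known for any polynomial factor. In fact, we show that it is NP-hard to distinguish lattices with $n$ independent vectors of length at most $r$ from lattices with no nonzero vector of length at most $n^{1/2-\epsilon}r$. At gap $\sqrt n$, this problem is in P.

Our reduction uses codes associated to sparse Grassmannian complexes, for which we determine all words of low weight. This characterization also shows that unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm solves unique-SVP with gap $n^{1/2-\epsilon}$, decodes lattices within $n^{-1/2+\epsilon}$ times their minimum distance, or corrects $N^\epsilon$ errors in linear codes of length $N$ and distance $N^{1-\epsilon}$.
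\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}
Many security proofs in lattice cryptography start from one of three worst-case problems: the shortest independent vectors problem (SIVP), the unique shortest vector problem (uSVP), and bounded distance decoding (BDD) \cite{Ajt96,AD97,Reg09}. Their approximability is much less well understood than that of the shortest and closest vector problems (SVP and CVP). The latter two were recently shown to be NP-hard within $n^{1/2-\epsilon}$ \cite{Son26,HS26b}, which matches a barrier at $\sqrt n$ \cite{AR05}.

These recent results do not transfer by any reduction that we know of. For SVP, a YES instance only needs to contain some short vector. For SIVP, the short vectors must span the whole space, while for uSVP they must span a single line. A reduction must therefore control all of the short vectors without being able to find any of them.

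In this paper, we obtain such control, and prove hardness for all three problems up to the exponent $1/2$. We describe our encoding in the language of Golowich's study of Grassmannian complexes that are sparse in their ambient space, and of two codes attached to such a complex \cite{Gol23}. That work aims at constructing high-dimensional expanders, and does not consider computational hardness. We construct sparse complexes for which a version of these two codes have the same low-weight words. We then show how to compute the span of those words, using a simulator of the kind found in zero-knowledge proofs.

\subsection{Background}
\label{sec:background}
This section defines the problems that we study and summarizes what is known about them. A lattice $\cL\subseteq\bZ^N$ is given by a basis, $n$ denotes its rank, and lengths are Euclidean. We let $\lambda_i(\cL)$ be the least $r$ such that $\cL$ contains $i$ linearly independent vectors of length at most $r$.

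\begin{definition}
Let $\gamma=\gamma(n)$ and $\alpha=\alpha(n)$.
\begin{itemize}
\item In \textbf{$\gamma$-GapSIVP}, we must distinguish $\lambda_n(\cL)\le r$ from $\lambda_n(\cL)>\gamma r$, given $\cL$ and $r^2$.
\item In \textbf{$\gamma$-uSVP}, we must find a shortest nonzero vector of a lattice with $\lambda_2(\cL)>\gamma\lambda_1(\cL)$.
\item In \textbf{$\alpha$-BDD}, we must find a lattice vector closest to a given target, which is promised to lie within distance $\alpha\lambda_1(\cL)$ of $\cL$.
\end{itemize}
\end{definition}

Bl\"omer and Seifert \cite{BS99} proved that GapSIVP is NP-hard for every constant factor, and hard for $2^{\log^{1-\epsilon}n}$ under quasipolynomial-time reductions. Guruswami, Micciancio and Regev \cite{GMR05} placed it in coNP for $\gamma=O(\sqrt n)$. To the best of our knowledge, every polynomial factor in between has remained open.

For the other two problems, the gap in our knowledge has been wider still. Under randomized reductions, Euclidean uSVP is NP-hard for factors $1+o(1)$ \cite{KS01,SD16}, and Euclidean BDD is NP-hard for $\alpha>1/\sqrt2$ \cite{LLM06}. Stronger results hold in $\ell_p$ norms with $p>2$ \cite{BP20,HeS25}. For linear codes, decoding is hard at any fixed fraction above $1/2$ of the minimum distance \cite{DMS03}. These Euclidean and Hamming decoding results stop short of the radius at which the answer becomes unique. For codes, hardness within that radius was raised as an open problem by Vardy \cite{Var97}.

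The closest prior work concerns CVP and SVP. Dinur, Kindler, Raz and Safra \cite{DKRS03} proved hardness of CVP within $n^{\Omega(1/\log\log n)}$. OpenAI \cite{Ope26} obtained the factor $n^{1/400}$, which Song \cite{Son26} raised to $n^{1/2-\epsilon}$. Wan \cite{Wan26} proved deterministic NP-hardness of Euclidean SVP. Hair and Sahai obtained polynomial factors for SVP when $p>2$ \cite{HS26a}, and then the optimal exponents for SVP in every $\ell_p$ norm and for the minimum distance of codes \cite{HS26b}.

\subsection{Main results}
This section states our two hardness theorems. Throughout the paper, $0<\epsilon<1/2$ is a fixed constant.

\begin{theorem}[Implied by Theorem~\ref{thm:sivp}]
\label{thm:sivpinf}
It is NP-hard, under deterministic polynomial-time many-one reductions, to distinguish
\[
\lambda_n(\cL)\le r\qquad\text{from}\qquad\lambda_1(\cL)>n^{1/2-\epsilon}r.
\]
In particular, $n^{1/2-\epsilon}$-GapSIVP is NP-hard.
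\end{theorem}

By \cite{GMR05}, the exponent for GapSIVP is optimal unless $\mathrm{NP}=\mathrm{coNP}$. The problem displayed above even passes from NP-hard to P at this exponent. Indeed, $\lambda_n\le r$ implies $\det\cL\le r^n$ by Hadamard's inequality, while $\lambda_1>\sqrt n\,r$ implies $\det\cL>r^n$ by Minkowski's theorem.

\begin{theorem}[Informal statement of Theorem~\ref{thm:unique}]
\label{thm:uniqueinf}
Under randomized reductions, it is NP-hard to solve $n^{1/2-\epsilon}$-uSVP, to solve $n^{-1/2+\epsilon}$-BDD, and to correct $N^\epsilon$ errors in a linear code of length $N$ and distance greater than $N^{1-\epsilon}$.
\end{theorem}

Both $\gamma$-uSVP and $1/(2\gamma)$-BDD reduce to $\gamma$-GapSVP \cite{LM09}. An exponent above $1/2$ in Theorem~\ref{thm:uniqueinf} would thus give hardness of GapSVP in a range where it lies in $\mathrm{NP}\cap\mathrm{coNP}$ \cite{AR05}.

\begin{remark}
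Theorem~\ref{thm:sivpinf} also implies hardness of SVP within $n^{1/2-\epsilon}$. That consequence is due to Hair and Sahai \cite{HS26b}, who prove it for square bases. Our proofs do not rely on \cite{Son26,HS26b}, but we do not claim that our encoding shares no ideas with theirs. The contribution here is the control over YES instances.
\end{remark}

\subsection{Lists on sparse Grassmannian complexes}
\label{sec:listsinf}
A Grassmannian complex $X$ is a family of subspaces of an ambient space $V_0$ that is closed under taking subspaces. Over $\bF_2$, Golowich \cite{Gol23} attaches to $X$ two matrices with $H_XG_X=0$. A word of $\ker H_X$ amounts to a linear functional on each face, with agreement on intersections. It lies in $\im G_X$ if it comes from one functional on $V_0$. He relates the quotient of these two codes to homology, and he uses low-rank tensors to make $X$ far smaller than the complete Grassmannian.

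Our codes are analogous, with each functional replaced by a \emph{list}, meaning a formal linear combination of functionals. We again obtain a code of locally consistent families, and a subcode of families that come from a list on $V_0^*$. The first is given by explicit equations, so a reduction can write it down. The second is the one whose words we understand. We show that for a suitable complex, the two have the same words of low weight.

\begin{theorem}[Informal statement of Theorem~\ref{thm:grass}]
For suitable $q$, $L$ and $s$, there is a Grassmannian complex in $\bF_q^L$ with $q^{O(\log L)}$ maximal faces, each of dimension at most $s+3$, on which every consistent family of lists with at most $q^{(1-\epsilon)s}$ terms each comes from a global list.
\end{theorem}

A single functional gives a word with one nonzero entry per face, whereas a word that is not global must have more than $q^{(1-\epsilon)s}$ entries on some face. Because the faces are so few, the ratio of these two weights is nearly the length of the code. Sparsity of the complex is thus what produces the gap.

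The theorem is only affordable for small $L$. We therefore apply it to the planes of a tensor product code, whose coordinates are rank-one tensors as in \cite{Gol23}. The outcome is Theorem~\ref{thm:encode}, which turns a constraint satisfaction problem into a linear system whose sparse solutions are all combinations of encoded satisfying assignments.

Several ingredients come from elsewhere. Consistent integer combinations of local assignments are the super-assignments of \cite{DKRS03}. Making one copy of an encoding for each way to satisfy a constraint follows \cite{Ope26,HS26a}. In place of the spectral expansion in \cite{Gol23}, we use the lossless expansion of multiplicity codes, due to Kalev and Ta-Shma \cite{KT22}. We also use the sumcheck identities \cite{LFKN92}, and an interpolation argument familiar from testing tensor codes \cite{BSS06}.

\subsection{Overview of the hardness proofs}
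If there is only one satisfying assignment, then the sparse solutions of our linear system lie on a line. Theorem~\ref{thm:uniqueinf} then follows from the theorem of Valiant and Vazirani \cite{VV86}.

For SIVP, we want to restrict the lattice to the span of the encoded assignments. If $v$ is a random encoded assignment, then its possible values span the column space of $\bE[vv^\top]$. Each entry of this matrix depends on just two coordinates of $v$. We randomize the assignment so that the joint distribution of any two coordinates can be computed without knowing a solution. Thus we can compute the span of the short vectors, even though we cannot find one of them. Hiding a witness from a few probes is a standard idea \cite{KPT97,ISW03}, but we have not seen it used to compute a span.

\subsection{Open questions}
We leave the following questions unanswered:
\begin{itemize}
\item Is it NP-hard to distinguish binary codes spanned by words of weight $N^\epsilon$ from binary codes of distance $N^{1-\epsilon}$? Our computation of the span relies on positivity over the reals.
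\item Can the short vectors in Theorem~\ref{thm:sivpinf} be made to form a basis of the lattice?
\end{itemize}

\subsection{Organization}
Section~\ref{sec:prelim} fixes parameters and treats lossless expansion. Section~\ref{sec:glue} shows how to glue lists together. Section~\ref{sec:grass} constructs our Grassmannian complexes, and Section~\ref{sec:encode} uses them to encode constraint systems. Sections~\ref{sec:sivp} and~\ref{sec:unique} prove the two main theorems.

\section{Preliminaries}
\label{sec:prelim}
This section introduces the notation and the expansion bound used in the rest of the paper. Logarithms are in base $2$.

\subsection{Parameters}
Let $c\ge30$ be an integer depending only on $\epsilon$. Let $\ell$ be an integer that is sufficiently large in terms of $c$. In our reductions, $\ell$ is logarithmic in the input size. Let $q$ be the least prime that is at least $\ell^c$, write $\bF=\bF_q$, and set
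\begin{gather*}
\rho=\lceil\ell/\log\ell\rceil,\qquad h=\ell^\rho,\qquad L=\ell^7,\qquad\Delta=\ell^{c-20},\qquad\eta=\ell^{-3},\\
B=2^{c^2\ell},\qquad D=2^{2\ell}B,\qquad t=2^{(c+4)\ell}.
\end{gather*}
Let $s$ be the least integer with $\Delta^{s+1}>qD$, and let $N=tq^{s+3}$. Then $1\le s\le\ell$ and $3\le\rho\le\ell$, and
\[
2^\ell\le h\le\ell2^\ell,\qquad q^\rho=2^{c\ell+o(\ell)},\qquad B\le q^{s+3}\le D^{c/(c-20)}2^{o(\ell)}.
\]
Thus $t=B^{O(1/c)}$ and $B\le N\le B^{1+O(1/c)}$. We choose $c$ so large that
\begin{equation}
\label{eq:gap}
t\le N^\epsilon\qquad\text{and}\qquad B\ge N^{1-\epsilon}.
\end{equation}
We call a computation \textbf{efficient} if it is deterministic and takes time $2^{O(\ell)}$.

\subsection{Lists and lossless families}
Fix a coefficient ring $R$, which is either $\bZ$ or a field. It need not be related to $\bF$.

\begin{definition}
A \textbf{list} on a finite set $\Omega$ is a vector $y\in R^\Omega$, and its \textbf{weight} is $|\supp y|$. Its \textbf{image} under a map $\pi:\Omega\to\Omega'$ is the list $u\mapsto\sum_{x\in\pi^{-1}(u)}y(x)$.
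\end{definition}

Taking images never increases the weight. We also call an image a restriction when $\pi$ is a restriction map.

\begin{definition}
A family of maps $(\pi_\alpha)_{\alpha\in A}$ on $\Omega$ is \textbf{$\delta$-lossless} if $\bE_{\alpha\in A}|\pi_\alpha(Y)|\ge(1-\delta)|Y|$ for every $Y\subseteq\Omega$ with $|Y|\le D$. The indices $\alpha$ are called \textbf{seeds}. A point of $Y$ is \textbf{isolated in $Y$ at $\alpha$} if no other point of $Y$ has the same image under $\pi_\alpha$.
\end{definition}

\begin{lemma}
\label{lem:basic}
Let $(\pi_\alpha)$ be $\delta$-lossless.
\begin{enumerate}
\item If $|Y|\le D$, then the expected number of non-isolated points of $Y$ is at most $2\delta|Y|$.
\item If $\delta<1/2$, then a list of weight at most $D$ whose images all vanish is zero.
\item Composing with a $\delta'$-lossless family, using an independent seed, gives a $(\delta+\delta')$-lossless family.
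\end{enumerate}
\end{lemma}
\begin{proof}
A fiber of size $j\ge2$ contributes $j-1\ge j/2$ to $|Y|-|\pi_\alpha(Y)|$, which gives the first item. The second follows because an isolated point of the support keeps its coefficient in the image. The third is immediate from the definition.
\end{proof}

\subsection{Lossless expansion of multiplicity codes}
The following lemma extends the expansion theorem of Kalev and Ta-Shma \cite{KT22} from polynomials to tuples of polynomials. The first part of the proof is essentially their argument. We say that two distinct tuples over $\bF[Z]$ \textbf{collide at $\alpha\in\bF$} if $(Z-\alpha)^s$ divides the first nonzero entry of their difference.

\begin{lemma}
\label{lem:kt}
Let $A\subseteq\bF$ have size at least $q/2$, and let $(\pi_\alpha)_{\alpha\in A}$ be maps on $\Omega$. Suppose that the points of $\Omega$ are labeled by distinct tuples of polynomials of degree less than $L^2$, all of the same length. Suppose also that distinct points with the same image under $\pi_\alpha$ always have labels that collide at $\alpha$. Then $(\pi_\alpha)$ is $\eta$-lossless.
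\end{lemma}
\begin{proof}
Let $b=(s+1)L^2\Delta$, so that $b<q$. First let $Y$ be a set of at most $D$ single polynomials. We construct sets $\Bad(f)\subseteq\bF$ of size at most $b$ such that $f,g\in Y$ can only collide at points of $\Bad(f)\cup\Bad(g)$.

For a polynomial $Q(Z,W_0,\dots,W_{s-1})$, write $Q[f]=Q(Z,f,f',\dots,f^{(s-1)})$. Since $\Delta^{s+1}>q|Y|$, there is a nonzero $Q_0$ with individual degrees less than $\Delta$ such that $Q_0[f]$ vanishes on $\bF$ for all $f\in Y$. As $\deg Q_0[f]\le b<q$, we have $Q_0[f]=0$. Obtain $Q_{i+1}$ by differentiating $Q_i$ with respect to the last variable $W_j$ that occurs in it, and stop when no $W_j$ occurs. Every $Q_i$ is nonzero because $\Delta\le q$, and the final one is a polynomial in $Z$ alone. So for each $f\in Y$ there is a least index $i(f)$ with $Q_{i(f)+1}[f]\ne0$. Let $\Bad(f)$ be the set of roots of this polynomial.

Suppose that $f$ and $g$ collide at $\alpha$, where $i=i(f)\le i(g)$. Then $Q_i[f]=Q_i[g]=0$. Let $W_j$ be the last variable in $Q_i$, and let $m$ be the order of vanishing of $g-f$ at $\alpha$, so that $j<s\le m<q$. Taylor expansion gives
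\[
0=Q_i[g]-Q_i[f]\equiv Q_{i+1}[f]\cdot(g-f)^{(j)}\pmod{(Z-\alpha)^{m-j+1}},
\]
since lower derivatives of $g-f$, and products of two of its derivatives of order at most $j$, vanish to order greater than $m-j$. But $(g-f)^{(j)}$ vanishes to order exactly $m-j$. Hence $\alpha\in\Bad(f)$.

Now let $Y$ be a set of at most $D$ tuples. We show by induction on $|Y|$ that there are such bad sets of size at most $2b\log|Y|$. Empty sets suffice if $|Y|=1$. Otherwise, partition $Y$ by the first entry that is not constant on $Y$. Let the classes be $Y_1,Y_2,\dots$, with entries $f_1,f_2,\dots$, where $Y_1$ is a largest class. Collisions within a class are covered by induction. For $i\ge2$, we add to the bad set of each member of $Y_i$ the roots of $f_i-f_1$, and the set $\Bad(f_i)$ obtained above from $\{f_2,f_3,\dots\}$. This covers collisions between classes. It adds at most $2b$ elements, and $|Y_i|\le|Y|/2$, so the induction goes through.

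Finally, $\pi_\alpha$ is injective on the points of $Y$ whose bad sets omit $\alpha$. The family is therefore $\delta$-lossless for $\delta=4b(\log D)/q=O(\ell^{-4})\le\eta$.
\end{proof}

\section{Gluing lists}
\label{sec:glue}
In this section, we show that if single points can be glued from their restrictions, and the restrictions are lossless, then lists can be glued as well. We will apply this principle twice.

\begin{definition}
A \textbf{cube of restrictions} over a seed set $A$ consists of a nonempty finite set $\Omega_a$ for each partial assignment $a$ of seeds to the directions $1,2,3$, and a map $\Omega_a\to\Omega_{a'}$ whenever $a'$ extends $a$. These maps must be compatible with composition. We use $\alpha,\beta,\gamma$ for seeds in directions $1,2,3$ respectively, and write $\Omega,\Omega_\alpha,\Omega_{\beta\gamma}$ and so on. Points or lists on $\Omega_\alpha$ and $\Omega_\beta$ \textbf{agree} if they have the same image in $\Omega_{\alpha\beta}$, and similarly for the other pairs of directions.
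\end{definition}

\begin{lemma}
\label{lem:glue}
Suppose that a cube of restrictions has the following two properties.
\begin{itemize}
\item[(L)] If $a$ assigns one or two directions, then the maps out of $\Omega_a$ in any one further direction form an $\eta$-lossless family.
\item[(G)] Let $u\in\Omega_\alpha$ for some $\alpha$, and let $u_\beta\in\Omega_\beta$ and $u_\gamma\in\Omega_\gamma$ be given for all $\beta,\gamma$. If $u,u_\beta,u_\gamma$ agree pairwise for at least a $1-16\eta$ fraction of pairs $(\beta,\gamma)$, then some $x\in\Omega$ restricts to $u_\beta$ for at least $7/8$ of all $\beta$.
\end{itemize}
Let $(y_\alpha),(y_\beta),(y_\gamma)$ be lists of weight at most $b\le D/3$, such that any two in different directions agree. Then some list on $\Omega$ of weight at most $2b$ restricts to $y_\beta$ for every $\beta$.
\end{lemma}
\begin{proof}
We remove one point at a time. For a single step, assume only that the lists agree and have weight at most $3b$. Let $Y_\alpha,Y_\beta,Y_\gamma$ be their supports, with average sizes $n_1,n_2,n_3$. Let $Y_{\beta\gamma}$ be the support of the common image of $y_\beta$ and $y_\gamma$, and define $Y_{\alpha\beta}$ likewise. Assume that $n_2>0$.

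If $u$ is isolated in $Y_\alpha$ at $\beta$, then its image lies in $Y_{\alpha\beta}$, so we may fix a point $u_\beta\in Y_\beta$ that agrees with $u$. For fixed $\alpha,\beta$, the map $u\mapsto u_\beta$ is injective on isolated points. Thus $n_2\ge(1-2\eta)n_1$ by Lemma~\ref{lem:basic}. The same inequality holds for every ordered pair of directions, and in particular $n_1>0$. If $u$ is not isolated, let $u_\beta\in\Omega_\beta$ be arbitrary. Define $u_\gamma$ in the same way.

Give mass $|A|^{-3}$ to each tuple $(\alpha,\beta,\gamma,u)$ with $u\in Y_\alpha$, so that the total mass is $n_1$. We discard tuples in three stages.
\begin{enumerate}
\item Discard the tuple unless $u$ is isolated in $Y_\alpha$ at both $\beta$ and $\gamma$. This removes mass at most $4\eta n_1$.
\item Discard it unless $u_\beta$ is isolated in $Y_\beta$ at both $\alpha$ and $\gamma$, and $u_\gamma$ is isolated in $Y_\gamma$ at both $\alpha$ and $\beta$. By injectivity, this removes mass at most $4\eta(n_2+n_3)$.
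\item For the remaining tuples, the images $w,w'$ of $u_\beta,u_\gamma$ in $\Omega_{\beta\gamma}$ both lie in $Y_{\beta\gamma}$, and $u\mapsto w$ is injective for fixed seeds. Discard the tuple unless $w$ is isolated in $Y_{\beta\gamma}$ at $\alpha$. As $|Y_{\beta\gamma}|\le|Y_\beta|$, this removes mass at most $2\eta n_2$.
\end{enumerate}
In total we discard at most $14\eta n_1/(1-2\eta)\le16\eta n_1$. For a surviving tuple, $w$ and $w'$ have the same image in $\Omega_{\alpha\beta\gamma}$ as $u$, so $w=w'$. Hence $u,u_\beta,u_\gamma$ agree pairwise. Also $y_\beta(u_\beta)=y_\alpha(u)$, because each of these two points is the only point of its support above their common image.

By averaging, there is a pair $(\alpha,u)$ that survives with at least a $1-16\eta$ fraction of $(\beta,\gamma)$. Take $x$ from (G). As $16\eta\le1/8$, for at least $3/4$ of all $\beta$ the point $x$ restricts to $u_\beta$ and $y_\beta(u_\beta)=y_\alpha(u)$. In every list, subtract $y_\alpha(u)$ from the coefficient of the restriction of $x$. The lists still agree, each weight grows by at most $1$, and $n_2$ drops by at least $3/4-1/4=1/2$.

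Initially $n_2\le b$. So we reach $n_2=0$ within $2b$ steps, and no weight exceeds $3b$ along the way. The points $x$ that we removed, with their coefficients, form the required list.
\end{proof}

\section{Sparse Grassmannian complexes}
\label{sec:grass}
In this section, we construct the complexes described in Section~\ref{sec:listsinf}. A \textbf{list on a subspace} $V\subseteq V_0$ will mean a list on the dual space $V^*$. Thus a list on $V$ restricts to a list on every $U\subseteq V$. We describe a complex by a family $\cV$ of faces whose downward closure it is.

\begin{theorem}
\label{thm:grass}
Let $V_0$ be an $\bF$-vector space of dimension at most $L$, and let $U_1,\dots,U_m$ be at most $q^4$ subspaces of dimension at most $s$. We can efficiently construct a family $\cV$ of $q^{O(\log L)}$ subspaces of dimension at most $s+3$, including all the $U_i$, with the following property. If lists $(y_V)_{V\in\cV}$ have weight at most $B$, and $y_V$ and $y_{V'}$ always have the same restriction to $V\cap V'$, then they are the restrictions of a list on $V_0$ of weight at most $L^5B$.
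\end{theorem}

\subsection{Subspaces defined by vanishing}
Identify $V_0$ with a space of polynomials in $\bF[Z]$ of degree less than $L$. For an integer $e\ge1$ and a subspace $V\subseteq V_0$, let
\[
V_\alpha=\{p\in V:(Z-\alpha)^e\text{ divides }p\}.
\]
We write $V_{\alpha\beta}=(V_\alpha)_\beta=V_\alpha\cap V_\beta$, and so on. Note that $\dim V_\alpha\ge\dim V-e$.

\begin{lemma}
\label{lem:wronskian}
Suppose that $\dim V\ge s+e$. Then $\dim V_\alpha=\dim V-e$ for all but at most $L^2$ values of $\alpha$. Furthermore, the restrictions $V^*\to V_\alpha^*$ are $\eta$-lossless over any set of at least $q/2$ seeds.
\end{lemma}
\begin{proof}
Let $\mathbf p=(p_1,\dots,p_r)$ be a basis of $V$ consisting of monic polynomials with distinct degrees. The leading coefficient of the Wronskian $\det(\mathbf p,\mathbf p',\dots,\mathbf p^{(r-1)})$ is the Vandermonde determinant of these degrees, which is nonzero as $L<q$. The Wronskian thus has at most $L^2$ roots. The space $V_\alpha$ is the common kernel of the $e$ functionals $p\mapsto p^{(i)}(\alpha)$ with $i<e$, and these are independent when $\alpha$ is not a root. This proves the first statement.

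For the second statement, we label $x\in V^*$ by the polynomial
\[
f_x=\det(\mathbf p,\mathbf p',\dots,\mathbf p^{(r-2)},x(\mathbf p)),
\]
which is linear in $x$ and has degree less than $L^2$. The labels are distinct. Indeed, if $f_x=0$ with $x\ne0$, then the constant vector $x(\mathbf p)$ equals $\sum_{i\le j}a_i\mathbf p^{(i)}$ for some $j\le r-2$ and $a_i\in\bF(Z)$ with $a_j\ne0$. Differentiating gives a nontrivial dependence among $\mathbf p,\dots,\mathbf p^{(j+1)}$, which is impossible because the Wronskian is nonzero.

By Lemma~\ref{lem:kt}, it remains to show that $(Z-\alpha)^s$ divides $f_x$ whenever $x$ vanishes on $V_\alpha$. For such $x$, the vector $x(\mathbf p)$ is a combination of $\mathbf p(\alpha),\dots,\mathbf p^{(e-1)}(\alpha)$. The $j$th derivative of $f_x$ is a combination of determinants whose rows are $x(\mathbf p)$ and $r-1$ derivatives of $\mathbf p$. The orders of these derivatives are distinct, and they sum to $\binom{r-1}2+j$. If some order $i<e$ is missing, then the sum is at least $\binom r2-i$, and so $j\ge r-1-i\ge s$. Hence for $j<s$ all orders below $e$ occur, and each determinant vanishes at $\alpha$.
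\end{proof}

\subsection{Construction}
We now build the complex by repeatedly replacing its largest faces $V$ with the subspaces $V_\alpha$.

\begin{proof}[Proof of Theorem~\ref{thm:grass}]
A \emph{diagram} is a collection of subspaces of $V_0$, called nodes, with some arrows $V\to U$ between nodes satisfying $U\subseteq V$. A subspace may occur as several nodes. A family of lists on the nodes is \emph{compatible} if $y_V$ restricts to $y_U$ along each arrow. The diagram is \emph{$\kappa$-exact} if, whenever $\kappa b\le D/2$, every compatible family with weights at most $b$ consists of the restrictions of a list on $V_0$ of weight at most $\kappa b$.

We start from the $1$-exact diagram with arrows $V_0\to U_i$, and we set $d=L$. Suppose that we have a $\kappa$-exact diagram whose nodes have dimension at most $d$, where $d\ge s+4$. Let $e=\lfloor(d-s)/4\rfloor$. We construct a $2\kappa$-exact diagram whose nodes have dimension at most $d-e$.

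First subdivide the arrows so that each lowers the dimension by at most $1$. This preserves $\kappa$-exactness. Call a node \emph{large} if its dimension exceeds $d-e$, and \emph{small} otherwise. Let $A_V=\{\alpha:\dim V_\alpha=\dim V-e\}$ if $V$ is large, and let $A_V=\bF$ if $V$ is small. We keep the small nodes and the arrows between them, and make two replacements.
\begin{itemize}
\item A large node $V$ is replaced by nodes $V_\alpha$ and $V_{\alpha\beta}$ for $\alpha,\beta\in A_V$, with arrows $V_\alpha\to V_{\alpha\beta}$ and $V_\beta\to V_{\alpha\beta}$.
\item An arrow $V\to U$ with $V$ large is replaced by arrows $V_\alpha\to U_\alpha$ for $\alpha\in A_V\cap A_U$. If $U$ is small, we create the node $U_\alpha$ and also add the arrow $U\to U_\alpha$.
\end{itemize}

Consider a compatible family on the new diagram with weights at most $b$, where $2\kappa b\le D/2$. For each large $V$, we apply Lemma~\ref{lem:glue} to the duals of $V,V_\alpha,V_{\alpha\beta},V_{\alpha\beta\gamma}$, with seed set $A_V$. Property (L) holds by Lemma~\ref{lem:wronskian}, as $\dim V_{\alpha\beta}>d-3e\ge s+e$.

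To verify (G), fix $\alpha\in A_V$. By Lemma~\ref{lem:wronskian}, for all but a $6L^2/q$ fraction of $(\beta,\gamma)$, the spaces $V_{\beta\gamma}$ and $V_{\alpha\beta\gamma}$ have codimensions $2e$ and $3e$ in $V$. Counting dimensions then gives
\[
V_\alpha+V_{\beta\gamma}=V.
\]
Suppose that in addition $u,u_\beta,u_\gamma$ agree pairwise. Then $u$ and $u_\beta$ have a unique common extension $x^\beta\in V^*$, and $u$ and $u_\gamma$ have a unique common extension $x^\gamma$. These extensions coincide on $V_\alpha$ and on $V_{\beta\gamma}$, so they are equal. This happens for at least a $1-16\eta-6L^2/q\ge7/8$ fraction of pairs. Hence $x=x^\gamma$ satisfies (G) for some $\gamma$.

We thus obtain a list $y_V$ of weight at most $2b$ that restricts to the given list on $V_\alpha$ for every $\alpha\in A_V$. Now consider an old arrow $V\to U$ with $V$ large. The difference between $y_U$ and the restriction of $y_V$ has weight at most $4b\le D$. It restricts to zero on $U_\alpha$ for all $\alpha\in A_V\cap A_U$, a set of at least $q/2$ seeds. As $\dim U\ge d-e\ge s+e$, the difference is zero by Lemmas~\ref{lem:basic} and~\ref{lem:wronskian}. So we have a compatible family on the old diagram, and it comes from a list on $V_0$ of weight at most $2\kappa b$. Every list on the new diagram is a restriction of one on the old diagram, so the new diagram is $2\kappa$-exact.

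We repeat with $d-e$ in place of $d$ until $d\le s+3$. Since $e\ge(d-s)/7$, there are at most $5\log L$ rounds. Each round multiplies the number of nodes and arrows by at most $8Lq^2\le q^3$, and the nodes $U_i$ are never large. The final diagram is therefore $L^5$-exact and has $q^{O(\log L)}$ nodes, including the $U_i$. Let $\cV$ be its set of subspaces. Lists that agree on intersections are compatible, and $L^5B\le D/2$, so the theorem follows.
\end{proof}

\section{Encoding constraint systems}
\label{sec:encode}
In this section, we combine Theorem~\ref{thm:grass} with a tensor product code in order to encode assignments of length $h$.

\subsection{Statement}
We use polynomials in $Z,T_1,\dots,T_\rho$. Their \textbf{weighted degree} gives weight $1$ to $Z$ and weight $s$ to each $T_i$. For $I\subseteq[\rho]$, let $P_k(I)$ be the space of polynomials over $\bF$ in $Z$ and $(T_i)_{i\in I}$ that have degree less than $k$ in each $T_i$, and weighted degree at most $\rho ks$.

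The \textbf{message space} is $\cM=P_\ell([\rho])$. Let $E=\{0,\dots,\ell-1\}\subseteq\bF$, and index the coordinates of $\bF^h$ by $E^\rho$. By interpolation, we identify $\bF^h$ with the messages that do not involve $Z$. A linear form $\omega$ on $\bF^h$ extends to messages by $\omega(f)=\sum_{v\in E^\rho}\omega_vf(Z,v)\in\bF[Z]$.

\begin{definition}
A \textbf{constraint system} consists of $m$ constraints $(\boldsymbol\omega_i,\Sigma_i)$, where $1\le m\le2^{2\ell}$. Here $\boldsymbol\omega_i$ is a tuple of at most $6$ independent linear forms on $\bF^h$, and $\Sigma_i$ is a set of $0/1$ tuples of the same length. A \textbf{solution} is a message $f\in\cM$ with $\boldsymbol\omega_i(f)\in\Sigma_i$ for all $i$.
\end{definition}

\begin{theorem}
\label{thm:encode}
Given a constraint system, we can efficiently construct an integer matrix $H$ with $N$ columns, for which there is a map $G$ from solutions to $\{0,1\}^N$ with the following properties.
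\begin{enumerate}
\item\label{it:complete} For every solution $f$, the vector $G(f)$ is nonzero, has weight at most $t$, and lies in $\ker H$.
\item\label{it:sound} Every $y\in R^N$ of weight at most $B$ with $Hy=0$ is an $R$-linear combination of vectors $G(f)$.
\item\label{it:local} For $z\in\Sigma_i$, there is a nonempty family $\Pi(\boldsymbol\omega_i,z)$ of affine maps $\pi:\cM\to\bF^{d_\pi}$, efficiently computable from $\boldsymbol\omega_i$ and $z$ alone. Apart from padding coordinates on which $G$ vanishes, the coordinates are the tuples $(i,z,\pi,u)$ with $\pi\in\Pi(\boldsymbol\omega_i,z)$ and $u\in\bF^{d_\pi}$. Such a coordinate of $G(f)$ equals $1$ exactly when $\boldsymbol\omega_i(f)=z$ and $\pi(f)=u$.
\end{enumerate}
\end{theorem}

\subsection{Lists on the planes of a tensor code}
Let $A=\bF\setminus\{0\}$, and let $\theta_\alpha=\alpha(Z-\alpha)^s$ for $\alpha\in A$. Fix $M\le6(\rho+1)$ and put
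\[
\Omega_I=P_\ell(I)\times P_{2\ell}(I)^M.
\]
For $i\in I$, substituting $T_i=\theta_\alpha$ gives a restriction map $\Omega_I\to\Omega_{I\setminus\{i\}}$. A \textbf{subcube} is a pair $(I,a)$ with $a\in A^{[\rho]\setminus I}$, and a list on it is a list on $\Omega_I$. We call it a \textbf{line} if $|I|=1$, and a \textbf{plane} if $|I|=2$. In both cases $\dim\Omega_I=O(\ell^6)\le L$.

\begin{lemma}
\label{lem:subst}
For each $i\in I$, the substitutions $T_i=\theta_\alpha$ form an $\eta$-lossless family on $\Omega_I$.
\end{lemma}
\begin{proof}
Label a point by its coefficients in $\bF[Z]$. Group them by component and by monomial in the variables other than $T_i$, and order each group by increasing power of $T_i$. Suppose that two points have the same image. In the first group where they differ, the differences $\delta_j$ satisfy $\sum_j\delta_j\theta_\alpha^j=0$. So $\theta_\alpha$ divides the first nonzero $\delta_j$, and Lemma~\ref{lem:kt} applies.
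\end{proof}

\begin{proposition}
\label{prop:planes}
Suppose that every plane carries a list of weight at most $L^5B$, and that planes through a common line restrict to the same list on it. Then these lists are the restrictions of a list on $\Omega_{[\rho]}$ of weight at most $2^\ell B$.
\end{proposition}
\begin{proof}
By induction on $|I|$, we construct lists of weight at most $2^{|I|}L^5B\le2^\ell B$ on all subcubes with $|I|\ge1$, compatible with restriction. The hypothesis provides them for lines and planes.

For a subcube with $|I|\ge3$, choose three directions in $I$, which we name $1,2,3$. We apply Lemma~\ref{lem:glue} to the substitutions in these directions. Property (L) is Lemma~\ref{lem:subst}. For (G), call $\beta$ \emph{good} if $u_\beta$ agrees with $u_\gamma$ for all but a $1/(4\ell+2)$ fraction of $\gamma$. The fraction of seeds that are not good is at most $16\eta(4\ell+2)\le1/8$. We find a point $x$ that restricts to $u_\beta$ for all good $\beta$. We may treat each component $P_k(I)$ separately, where $k\in\{\ell,2\ell\}$.

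Pick $k$ good seeds and interpolate their points $u_\beta$ in the variable $T_2$. This gives a polynomial $x$ over $\bF(Z)$ with degree less than $k$ in each $T_i$. Let $\beta$ be any good seed. For at least half of all $\gamma$, the point $u_\gamma$ agrees with $u_\beta$ and with the $k$ chosen points. For these $\gamma$, the polynomials $x|_{T_3=\theta_\gamma}$ and $u_\gamma$ coincide at $k$ values of $T_2$, so they are equal. Consequently $x|_{T_2=\theta_\beta}$ and $u_\beta$ coincide at $|A|/2\ge k$ values of $T_3$, so they too are equal.

We must check that $x\in P_k(I)$. By the previous paragraph, $x$ is given by Lagrange's formula from any $k$ good seeds. Let $\zeta$ be any element of the algebraic closure of $\bF$. The map $\beta\mapsto\theta_\beta(\zeta)=\beta(\zeta-\beta)^s$ is at most $(s+1)$-to-one, and there are more than $k(s+1)$ good seeds. So we can choose $k$ good seeds with distinct values $\theta_\beta(\zeta)$, and the formula shows that $x$ has no pole at $Z=\zeta$. Hence the coefficients of $x$ lie in $\bF[Z]$. Moreover, in each Lagrange factor $(T_2-\theta_{\beta'})/(\theta_\beta-\theta_{\beta'})$, the numerator and the denominator both have weighted degree exactly $s$. The weighted degree of $x$ is thus at most $\rho ks$, which proves (G).

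Lemma~\ref{lem:glue} now gives a list $y$ with the correct restrictions in direction $2$. Restrict $y$ in any other direction, and subtract the list already constructed there. The difference has weight at most $D$, and all of its restrictions in direction $2$ vanish. It is therefore zero by Lemmas~\ref{lem:basic} and~\ref{lem:subst}, which completes the induction.
\end{proof}

\subsection{Encoding one affine subspace}
\label{sec:block}
Fix independent forms $\boldsymbol\omega=(\omega_j)_j$, at most $6$ in number, and values $z=(z_j)_j$. We now define a block of coordinates and equations for the nonempty affine space
\[
\cA(\boldsymbol\omega,z)=\{f\in\cM:\boldsymbol\omega(f)=z\}.
\]
Let $\hat\omega_j\in\cM$ interpolate the coefficients of $\omega_j$ on $E^\rho$. Consider tuples $x=(f,(g_{j,i})_{j,\,0\le i\le\rho})\in\Omega_{[\rho]}$ that satisfy the sumcheck identities
\begin{equation}
\label{eq:sumcheck}
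g_{j,0}=\hat\omega_jf,\qquad g_{j,i}=\sum_{v\in E}g_{j,i-1}|_{T_i=v}\quad(1\le i\le\rho),\qquad g_{j,\rho}=z_j.
\end{equation}
The first two identities determine each $g_{j,i}\in P_{2\ell}([\rho])$ as a linear function of $f$, and give $g_{j,\rho}=\omega_j(f)$. So we may identify the solutions of~\eqref{eq:sumcheck} with $\cA(\boldsymbol\omega,z)$.

On a plane $(I,a)$, we can state the restrictions of the first and last identities, and of the middle ones with $i\in I$. They define an affine subspace $\cP_{I,a}\subseteq\Omega_I$, which contains the restrictions of all points of $\cA(\boldsymbol\omega,z)$. We consider two kinds of affine maps from $\cP_{I,a}$ to $\bF^s$.
\begin{itemize}
\item A \textbf{line tag} is specified by a line in the plane and a seed $\alpha\in\bF$. It restricts to the line, reads the coordinates of the result in a fixed order as the coefficients of a polynomial of degree less than $L$, and reduces this polynomial modulo $(Z-\alpha)^s$.
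\item A \textbf{message tag} is specified by a point $a'\in A^\rho$ extending $a$ and a seed $\alpha\in\bF$. It outputs $f(Z,\theta_{a'_1},\dots,\theta_{a'_\rho})$ modulo $(Z-\alpha)^s$.
\end{itemize}
The tags of a fixed line are $\eta$-lossless on that line by Lemma~\ref{lem:kt}. The message tags, taken over all $a'$ and $\alpha$, are $(\rho+1)\eta$-lossless on $\cM$ by Lemmas~\ref{lem:basic}, \ref{lem:kt} and~\ref{lem:subst}.

For each plane, choose an origin in $\cP_{I,a}$, and let $V_0$ be the space of linear forms on it. Each of the at most $q^4$ tags factors through the restriction to some subspace $U\subseteq V_0$ of dimension at most $s$. Apply Theorem~\ref{thm:grass} to these subspaces. The block holds one list for each plane and each resulting face $V\in\cV$. In particular, it determines a list on $\bF^s$ for each tag of each plane. We impose two families of linear equations:
\begin{enumerate}
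\item Within a plane, the lists on any two faces have the same restriction to their intersection.
\item Two planes through a common line give the same list for each tag of that line.
\end{enumerate}
The block has at most $\rho^2q^\rho q^{O(\log L)}\le2^{(c+1)\ell}$ faces. Each face gives an affine map $\cA(\boldsymbol\omega,z)\to\cP_{I,a}\to V^*\cong\bF^{\dim V}$, which we extend to an affine map on $\cM$ by any fixed rule. These maps form the family $\Pi(\boldsymbol\omega,z)$. The construction is efficient, as it only needs linear algebra in dimension $2^{O(\ell)}$ and enumeration of sets of size at most $q^{s+3}$.

\begin{lemma}
\label{lem:block}
If the lists of a block have weight at most $B$ and satisfy its equations, then they are the images under $\Pi(\boldsymbol\omega,z)$ of a list on $\cA(\boldsymbol\omega,z)$ of weight at most $2^\ell B$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:grass}, the lists within a plane come from a list on $\cP_{I,a}$ of weight at most $L^5B$. Since line tags are lossless, planes through a common line restrict to the same list on it. Proposition~\ref{prop:planes} then gives a list $y$ on $\Omega_{[\rho]}$ of weight at most $2^\ell B$. It remains to show that every $x\in\supp y$ satisfies~\eqref{eq:sumcheck}.

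Write one of the identities as $\Psi(x)=0$, and choose a pair $I$ of directions such that it is imposed on the planes $(I,a)$. Suppose that $Y=\{x\in\supp y:\Psi(x)\ne0\}$ is nonempty, and choose $a$ at random. For each $x\in Y$, the polynomial $\Psi(x)$ vanishes on the plane with probability at most $2\rho\ell/(q-1)$ by the Schwartz--Zippel lemma. The expected fraction of points that are not isolated in $Y$ is at most $2\rho\eta$.

These two bounds sum to less than $1$. So for some plane, some $x\in Y$ is isolated in $Y$ and violates the identity on that plane. No point of $\supp y$ outside $Y$ has the same restriction, since those points satisfy the identity. The list on this plane thus has a nonzero entry outside $\cP_{I,a}$, a contradiction.
\end{proof}

\subsection{Combining the constraints}
\begin{proof}[Proof of Theorem~\ref{thm:encode}]
Take one block for each constraint $i$ and each $z\in\Sigma_i$. In a block, read each message tag from the plane in directions $\{1,2\}$ through its point. For every message tag, add equations stating that the sum of its lists over the blocks $(i,z)$ with $z\in\Sigma_i$ is the same for all $i$.

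There are at most $64\cdot2^{2\ell}\cdot2^{(c+1)\ell}\le t$ faces in total, each with at most $q^{s+3}$ coordinates. Pad to $N$ coordinates, and require the new ones to vanish. Let $H$ be the matrix of all these equations, and define $G$ by item~\ref{it:local}. Then item~\ref{it:complete} holds by construction.

For item~\ref{it:sound}, let $Hy=0$ with $y$ of weight at most $B$. Lemma~\ref{lem:block} gives a list $y_{i,z}$ on $\cA(\boldsymbol\omega_i,z)$ for each block. Let $y_i=\sum_zy_{i,z}$, which is a list on $\cM$. Each difference $y_i-y_{i'}$ has weight at most $128\cdot2^\ell B\le D$, and its images under all message tags vanish. So all $y_i$ equal a single list $y^*$.

For fixed $i$, the spaces $\cA(\boldsymbol\omega_i,z)$ are disjoint. Hence $y_{i,z}$ is the part of $y^*$ supported on $\cA(\boldsymbol\omega_i,z)$, and every $f\in\supp y^*$ satisfies constraint $i$. Therefore $\supp y^*$ consists of solutions, and $y=\sum_fy^*(f)G(f)$.
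\end{proof}

\section{Hardness of short independent vectors}
\label{sec:sivp}
In this section, we prove the following theorem.

\begin{theorem}
\label{thm:sivp}
There is a deterministic polynomial-time algorithm that maps a system of quadratic equations over $\bF_2$ to a lattice $\cL\subseteq\bZ^N$ with the following properties.
\begin{itemize}
\item If the system is satisfiable, then $\cL\ne\{0\}$, and the $0/1$ vectors in $\cL$ of weight at most $N^\epsilon$ span the same real vector space as $\cL$.
\item Otherwise, every nonzero vector in $\cL$ has weight greater than $N^{1-\epsilon}$.
\end{itemize}
\end{theorem}

Satisfiability of quadratic equations over $\bF_2$ is NP-complete. So Theorem~\ref{thm:sivpinf} follows by taking $r^2=\lfloor N^\epsilon\rfloor$ and using $n\le N$. Here we may assume that $\epsilon$ is rational, and we output a fixed NO instance if $\cL=\{0\}$.

\subsection{Constraints that can be simulated in pairs}
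We first ensure that two constraints reveal nothing about a satisfying assignment.

\begin{lemma}
\label{lem:simulate}
A system of quadratic equations over $\bF_2$ can be transformed in polynomial time into an equisatisfiable set of Boolean constraints, where constraint $i$ involves a set $J_i$ of at most $6$ variables. The transformation also outputs a distribution $\mu_{i,i'}$ on $\{0,1\}^{J_i\cup J_{i'}}$ for all $i,i'$, possibly equal. If the system is satisfiable, then some distribution on satisfying assignments has all the $\mu_{i,i'}$ as marginals.
\end{lemma}
\begin{proof}
Replace each variable by a sum of $5$ new variables, called shares. After expanding, each equation says that $\tau_1+\dots+\tau_k=0$, where each term is a constant or a product of at most two shares. Add zero terms so that $k\ge5$.

For each equation, take the graph on $\bZ/k\bZ$ that joins vertices at distance $1$ or $2$. It is $4$-regular, and it stays connected after any two vertices are deleted. Put a new variable on each edge. The constraint at vertex $v$ says that its four edges sum to $\tau_v$ modulo $2$. In a connected graph, prescribed sums at the vertices can be realized exactly when they total zero. So the constraints are satisfiable exactly when the original system is.

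To define $\mu_{i,i'}$, choose the shares in the two constraints uniformly, and then choose their edge variables uniformly subject to these two constraints.

Now fix a solution of the original system. Choose all shares uniformly subject to their sums, and then all edge variables uniformly subject to all the constraints. Two constraints involve at most $4$ shares, so these shares are jointly uniform. Condition on all the shares. Any assignment to the edges at the two vertices that satisfies their two constraints extends to all edges, because each remaining graph is connected and its remaining prescribed sums total zero. By linearity, all such assignments have equally many extensions. The marginal is therefore $\mu_{i,i'}$.
\end{proof}

\subsection{Masking the assignment}
A coordinate of $G(f)$ depends on a map $\pi$ as well as on a constraint, and $\pi$ may involve all the variables. We next hide the variables from these maps.

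Let the instance from Lemma~\ref{lem:simulate} have $W$ variables and $m$ constraints. Choose $\ell$ with $W,m\le2^{\ell-1}$. Let $\bK$ be the smallest extension of $\bF$ with $|\bK|>m^2N^2W$. It has degree $h'=O(\ell)\le h-W$, and we identify it with $\bF^{h'}$. Given $\nu_1,\dots,\nu_W\in\bK$, we represent variable $j$ by the linear form
\[
\omega_j(x)=x_j+\langle\nu_j,(x_{W+1},\dots,x_{W+h'})\rangle
\]
on $\bF^h$. These forms are independent. The Boolean constraints now give a constraint system with $\boldsymbol\omega_i=(\omega_j)_{j\in J_i}$, which has a solution exactly when they are satisfiable.

Let $\Phi_i$ be the set of linear forms on $\bF^h$ that are linear combinations of the coordinates of the linear part of a single map $\pi\in\Pi(\boldsymbol\omega_i,z)$, for some $z\in\Sigma_i$. By item~\ref{it:local} of Theorem~\ref{thm:encode}, we have $|\Phi_i|\le N$, and $\Phi_i$ depends on the $\nu_j$ only through those with $j\in J_i$.

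\begin{lemma}
\label{lem:mask}
We can efficiently find $\nu_1,\dots,\nu_W$ with the following property. If $\phi\in\Phi_i$ and $\phi'\in\Phi_{i'}$ satisfy $\phi+\phi'=\sum_ja_j\omega_j$, then $a_j=0$ for all $j\notin J_i\cup J_{i'}$.
\end{lemma}
\begin{proof}
Fix distinct $\xi_1,\dots,\xi_W\in\bK$. Choose a uniform polynomial $g$ over $\bK$ of degree less than $12$ and a uniform $\zeta\in\bK$, and set $\nu_j=g(\xi_j)+\zeta^j$.

Fix $i,i'$ and let $J=J_i\cup J_{i'}$, so that $|J|\le12$. Write $g=g_1+g_2$, where $\deg g_1<|J|$ and $g_2(\xi_j)=0$ for $j\in J$. Condition on $g_2$ and $(\nu_j)_{j\in J}$. This fixes $\Phi_i$ and $\Phi_{i'}$, and it leaves $\zeta$ uniform. The polynomial $g_1$ interpolates the values $\nu_j-\zeta^j$ for $j\in J$. So for $j\notin J$, the element $\nu_j$ equals $\zeta^j$ plus a fixed linear combination of $1$ and the powers $\zeta^{j'}$ with $j'\in J$.

Now fix $\phi,\phi'$. The first $W$ coefficients of $\phi+\phi'$ determine the only possible values of the $a_j$. The next $h'$ coefficients then prescribe the value of $\sum_ja_j\nu_j$. If $a_j\ne0$ for some $j\notin J$, then this sum is a nonconstant polynomial in $\zeta$ of degree at most $W$. It takes the prescribed value with probability at most $W/|\bK|$.

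By a union bound, the property fails with probability at most $m^2N^2W/|\bK|<1$. There are $|\bK|^{13}=2^{O(\ell)}$ choices of $(g,\zeta)$, and we can test each of them efficiently.
\end{proof}

\subsection{Computing the span}
\begin{proof}[Proof of Theorem~\ref{thm:sivp}]
Fix the $\nu_j$ from Lemma~\ref{lem:mask}, and take $H$ and $G$ from Theorem~\ref{thm:encode}. For $w\in\bF^W$, let $x(w)$ be uniform on the affine space $\{x\in\bF^h:\omega_j(x)=w_j\text{ for all }j\}$.

Consider two coordinates $(i,z,\pi,u)$ and $(i',z',\pi',u')$, and let $J=J_i\cup J_{i'}$. The pair $(\pi(x(w)),\pi'(x(w)))$ is uniform on an affine subspace. This subspace is cut out by the linear combinations of its entries that are constant. Such a combination has linear part $\phi+\phi'$ with $\phi\in\Phi_i$ and $\phi'\in\Phi_{i'}$, and it is constant exactly when $\phi+\phi'$ lies in the span of the $\omega_j$. By Lemma~\ref{lem:mask}, its value then depends only on $w|_J$. Hence the distribution of the pair depends only on $w|_J$.

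Define an $N\times N$ matrix $\Gamma$ whose entry at these two coordinates is
\[
\Pr\big[\,w|_{J_i}=z,\quad w|_{J_{i'}}=z',\quad\pi(x(w))=u,\quad\pi'(x(w))=u'\,\big],
\]
where $w|_J$ is drawn from $\mu_{i,i'}$ and $w$ is zero outside $J$. The rows and columns of padding coordinates are zero. Each entry is a rational number that we can compute efficiently by linear algebra over $\bF$, whether or not the system is satisfiable. We output a basis of
\[
\cL=\bZ^N\cap\ker H\cap\im\Gamma.
\]
This is the set of integer points of an explicit rational subspace, so a basis can be found in polynomial time using Hermite normal form.

If the system is unsatisfiable, then there are no solutions. By item~\ref{it:sound} of Theorem~\ref{thm:encode} and~\eqref{eq:gap}, every nonzero vector of $\cL$ has weight greater than $B\ge N^{1-\epsilon}$.

If it is satisfiable, draw $w$ from the distribution on satisfying assignments in Lemma~\ref{lem:simulate}. Then $x(w)$ is a solution, and we let $v=G(x(w))$. The marginal of $w$ on each set $J$ is $\mu_{i,i'}$, and we showed that the values outside $J$ do not affect the probability above. Therefore
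\[
\Gamma=\bE[vv^\top].
\]
As $a^\top\Gamma a=\bE[\langle a,v\rangle^2]$ for real $a$, the kernel of $\Gamma$ is the orthogonal complement of the possible values of $v$. So these values span $\im\Gamma$, which contains $\cL$. Each of them is a nonzero $0/1$ vector of weight at most $t\le N^\epsilon$ in $\ker H$, and thus lies in $\cL$.
\end{proof}

\section{Hardness of unique decoding}
\label{sec:unique}
In this section, we apply Theorem~\ref{thm:encode} to formulas with at most one satisfying assignment. We use the following result.

\begin{theorem}[Valiant and Vazirani \cite{VV86}]
\label{thm:vv}
Suppose that a randomized polynomial-time algorithm rejects all unsatisfiable 3CNF formulas, and accepts each formula that has exactly one satisfying assignment with probability at least $1/2$. Then $\mathrm{NP}=\mathrm{RP}$.
\end{theorem}

\begin{theorem}
\label{thm:unique}
If any of the following problems has a randomized polynomial-time algorithm, then $\mathrm{NP}=\mathrm{RP}$.
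\begin{enumerate}
\item $n^{1/2-\epsilon}$-uSVP.
\item $n^{-1/2+\epsilon}$-BDD.
\item Over any fixed finite field: given a linear code of length $N$ and distance greater than $N^{1-\epsilon}$, and a word within distance $N^\epsilon$ of the code, find the nearest codeword.
\end{enumerate}
\end{theorem}
\begin{proof}
Given a 3CNF formula, choose $\ell$ so that it has at most $2^\ell$ variables and clauses. Represent its variables by coordinates of $\bF^h$. Take one constraint for each clause. Add constraints requiring each variable to lie in $\{0,1\}$, and each unused coordinate to equal $0$. A solution $f\in\cM$ then has constant values on $E^\rho$, so it does not involve $Z$. Thus solutions correspond bijectively to satisfying assignments.

Take $H$ and $G$ from Theorem~\ref{thm:encode}. Let $R=\bZ$ for the first two problems, and let $R$ be the given field for the third. Put $K=\{y\in R^N:Hy=0\}$. In each case we try to produce a vector, and we accept only if it is a nonzero element of $K$ of weight at most $t$. We stop the assumed algorithm if it exceeds its time bound. An unsatisfiable formula is never accepted, by item~\ref{it:sound} of Theorem~\ref{thm:encode}.

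Now suppose that there is exactly one solution $f$, and let $v=G(f)$. By the same item, every element of $K$ of weight at most $B$ is a multiple of $v$. By Theorem~\ref{thm:vv}, it suffices to recover $\pm v$.

For uSVP, we have $\lambda_1(K)\le\sqrt t$ and $\lambda_2(K)>\sqrt B$. By~\eqref{eq:gap}, the ratio exceeds $N^{1/2-\epsilon}\ge n^{1/2-\epsilon}$, so the algorithm returns $\pm v$. If $K$ has rank $1$, we simply take its generator.

For the decoding problems, choose one map $\pi_z\in\Pi(\boldsymbol\omega_1,z)$ for each $z\in\Sigma_1$. Let $\sigma(y)$ be the sum of the coordinates $(1,z,\pi_z,u)$ of $y$ over all $z$ and $u$, so that $\sigma(v)=1$. Then $K_0=K\cap\ker\sigma$ contains no nonzero multiple of $v$, and hence all of its nonzero vectors have weight greater than $B$.

By linear algebra over $R$, find some $y\in K$ with $\sigma(y)=1$, and reject if there is none. Since $y-v\in K_0$, the vector $y$ is within Hamming distance $t$ of $K_0$. When $R=\bZ$, it is also within Euclidean distance $\sqrt t$, while $\lambda_1(K_0)>\sqrt B$. By~\eqref{eq:gap}, the pair $(K_0,y)$ satisfies the promise of the relevant problem. Its unique answer is $y-v$, from which we recover $v$. If $K_0=\{0\}$, then already $y=v$.
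\end{proof}

\end{document}
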